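\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\DM}{DM}

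\title{\bf An equivariant homotopy type for sl(n)-link homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n$ we attach to a link a finite $U(n)$-spectrum, equal to $\mathbb{CP}^{n-1}_+$ for the unknot, whose rational equivariant cohomology is the equivariant $sl_n$-homology introduced by Krasner. It is the realization of a motivic link invariant which determines the bigraded equivariant Khovanov-Rozansky complex over the integers. We compute its fixed points under tori and deduce that, for $n\geq 3$, it separates links that the equivariant complex does not.
\end{abstract}

\section{Introduction}

In \cite{KR}, M. Khovanov and L. Rozansky categorified the quantum $sl_n$-polynomial $P_n(L)$ by a bigraded theory which sends the unknot to $\Q[x]/(x^n)$. D. Krasner \cite{Kr} showed that this theory is the specialization at $a_i=0$ of a link homology over $\Q[a_0,\dots,a_{n-2}]$, in which $x^n$ is replaced by $x^n+a_{n-2}x^{n-2}+\dots+a_0$.

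His theorem has since been extended in several ways. H. Wu \cite{Wu} treated colored links. The foams of H. Queffelec and D. Rose \cite{QR} and of L.-H. Robert and E. Wagner \cite{RoW} give a version over the integers. M. Ehrig, D. Tubbenhauer and P. Wedrich \cite{ETW} proved functoriality, and Rose and Wedrich \cite{RsW} determined the specializations at complex values of the $a_i$. We write
$$S=\Z[a_0,\dots,a_{n-1}],\qquad A=S[x]/(x^n+a_{n-1}x^{n-1}+\dots+a_0),$$
with $\deg x=2$ and $\deg a_i=2(n-i)$. We denote by $C_n(L)$ the integral equivariant complex. It is a complex of free graded $S$-modules, with homology $H_n^{i,j}(L)$.\\

\textbf{Cohomology and link homology} \ The name ``equivariant'' comes from the isomorphisms
$$S\cong H^*(BU(n),\Z),\qquad A\cong H^*_{U(n)}(\mathbb{CP}^{n-1},\Z).$$
It is natural to ask for an object with a $U(n)$-action that does for every link what $\mathbb{CP}^{n-1}$ does for the unknot. For the Hopf link and the trefoil, J. Wang \cite{Wa} found that spaces of $SU(n)$-representations play this role. The symplectic theory of C. Manolescu \cite{Ma} is defined for all links, but for general $n$ its agreement with $sl_n$-homology is conjectural, see \cite{AHM}.\\

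\textbf{Homotopy types} \ R. Lipshitz and S. Sarkar \cite{LS} refined $sl_2$-homology to a wedge of spectra indexed by the quantum grading. D. Jones, A. Lobb and D. Sch\"utz \cite{JLS} gave an $sl_n$ analogue for matched diagrams.

The construction closest to ours is due to N. Kitchloo \cite{Ki}. To a braid on $r$ strands he assigns a filtered $U(r)$-spectrum, made of Bott-Samelson spaces, with triply graded homology as the $E_2$-term of its spectral sequence. T. Mej\'ia G\'omez \cite{Me} proved that $sl_n$-homology appears when one uses a twisted cohomology theory instead. There $n$ enters through the twisting, and the group $U(n)$ plays no role.

The aim of this paper is to answer the question above for all $n$ and all links. If $L$ has $m$ components and $lk$ is the sum of their pairwise linking numbers, put $\eta=(n-1)(m+2\,lk)$.

\begin{theorem}\label{main}
Let $n\geq1$. To an oriented link $L$ one can attach a $GL_n$-equivariant motivic spectrum $\fX_n(L)$ over $\C$ whose equivalence class is an invariant of $L$. Its complex realization is a finite genuine $U(n)$-spectrum $X_n(L)$, and $X_n(unknot)=\Sigma^\infty\mathbb{CP}^{n-1}_+$. Moreover:

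$1)$ The weight complex of $\fX_n(L)$ is $C_n(L)\{\eta\}$. Thus $\fX_n(L)$ determines the bigraded integral complex up to homotopy.

$2)$ There is a spectral sequence from $H_n(L)$ to $H^*_{U(n)}(X_n(L),\Z)$. For $G=U(n)$, $SU(n)$ or the trivial group there is an isomorphism of $H^*(BG,\Q)$-modules
$$H^*_G(X_n(L),\Q)\cong H\big(C_n(L)\otimes_S H^*(BG,\Q)\big),$$
where bidegree $(i,j)$ on the right has degree $i+j+\eta$. The right side is Krasner's homology for $G=SU(n)$, and Khovanov-Rozansky homology for trivial $G$.

$3)$ Let $n=n_1+\dots+n_k$, and let $\mathbb{T}$ be the center of $U(n_1)\times\dots\times U(n_k)$. The geometric $\mathbb{T}$-fixed points of $X_n(L)$ are
$$\bigvee_{L=L_1\cup\dots\cup L_k}\Sigma^{2\sum_{a<b}lk(L_a,L_b)}\,X_{n_1}(L_1)\wedge\dots\wedge X_{n_k}(L_k),$$
where the wedge runs over the colorings of the components of $L$ by $1,\dots,k$.

$4)$ For each $n\geq3$ there are two links with homotopy equivalent complexes $C_n$ and inequivalent $U(n)$-spectra $X_n$.
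\end{theorem}

Part $3)$ is a form, at the level of spectra, of the decomposition by multiplicities of roots that Krasner predicted and \cite{RsW} proved in homology.

The spectrum is explicit. It is a Thom spectrum over a variety of chains of flags in a vector space, which carries an automorphism $g$ and $n$ vectors generating it under $g$. The use of chains of flags, and of weights as a second grading, goes back to the geometric constructions of triply graded homology by B. Webster and G. Williamson \cite{WW} and M.-T. Trinh \cite{Tr}. What we add are the $n$ vectors and the divisor $\tr g=1$.

In section $2$ we define a trace on the motivic Hecke category, compute the effect of closing off a strand, and compare the result with matrix factorizations. Section $3$ defines the invariant and proves parts $1)$ and $2)$. Section $4$ proves invariance. Section $5$ contains parts $3)$ and $4)$ and the questions we leave open.

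\section{Quot Schemes and Motivic Spectra}

\textbf{Basic definitions:} Our stacks are quotients of quasi-projective complex schemes by linearized actions of reductive groups, and they lie over $BGL_n$. A \emph{variety} is a quasi-projective variety with a $GL_n$-action, regarded as such a stack, and $p$ always denotes its map to $BGL_n$. Let $W$ be the standard representation of $GL_n$.

We use the genuine stable motivic categories $\SH(\mathcal X)$, with unit $\one$ and shift $[1]$. The following facts are in \cite[Theorem 1.1]{Ho} and \cite[Theorem A and Appendix A]{KhRa}.
\begin{itemize}
\item There are functors $\otimes,f^*,f_*$ for all maps, and $f_!,f^!$ for quasi-projective representable maps. They satisfy base change, the projection formula and the localization triangles, and $f_!=f_*$ for proper $f$.
\item Pullback along an affine bundle is fully faithful.
\item A virtual vector bundle $\xi$ has an invertible Thom twist $\Sigma^\xi$, additive in exact sequences. For smooth $f$ we have $f^!=\Sigma^{T_f}f^*$, and for a smooth variety $X$ we have $p_!\Sigma^{T_X}\one=\Sigma^\infty X_+$.
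\item If $i:\Delta\to X$ is a closed embedding of smooth stacks with normal bundle $N$ and open complement $j$, then
\begin{equation}\label{gysin}
j_*\one=\cone(i_*\Sigma^{-N}\one\longrightarrow\one).
\end{equation}
This commutes with pullback along maps transverse to $\Delta$.
\end{itemize}
Note that $\Sigma^E\cong\Sigma^{E^\vee}$, because $\{\langle e,\phi\rangle=1\}\subset E\oplus E^\vee$ is an affine bundle over both $E\setminus0$ and $E^\vee\setminus0$.

We also use the functor $\sM$ from $\SH(\mathcal X)$ to Borel-equivariant integral motives $\DM(\mathcal X)$, and the Betti realization from there to equivariant complexes of sheaves of abelian groups \cite{KhRa,CD,Ay}. Both commute with $\otimes,f^*,f_!$. In $\DM$ the twist by a virtual bundle of rank $k$ is $(k)[2k]$.

Let $\Psi=j_*\one$ for the inclusion $j:\A^1\setminus\{1\}\to\A^1$. For a function $f$ write $\Psi(f)=f^*\Psi$; thus $\Psi(0)=\one$. The object $\Psi$ is a familiar substitute for the sheaf of an additive character.

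\begin{lemma}\label{psi}
$1)$ If $q$ is an affine line bundle and $j$ is the complement of a section, then $q_!j_*\one=0$.

$2)$ Let $f$ be a function on $\mathcal X$ and $t$ the coordinate on $\A^1$. The $!$-pushforward of $\Psi(t+f)$ to $\mathcal X$ is $0$ from $\A^1\times\mathcal X$, and is $\Psi(f)[-1]$ from $\Gm\times\mathcal X$.
\end{lemma}

\emph{Proof:} By (\ref{gysin}), $q_!j_*\one$ is a twist of the cone of the map of suspension spectra induced by the section. This map is an equivalence. The first claim of $2)$ is a special case, and the second follows by localization at $t=0$. $\square$\\

\textbf{Kernels:} Let $\cH_r$ be the stack of triples $(V,F,F')$, where $V$ is an $r$-dimensional vector space and $F,F'$ are complete flags in $V$, multiplied by $BGL_n$. Objects of $\SH(\cH_r)$ are called \emph{kernels}. They have the convolution product
$$K*K'=pr_{13!}(pr_{12}^*K\otimes pr_{23}^*K'),$$
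whose unit $I$ is the constant object on the diagonal. Put $\cL_i=F_i/F_{i-1}$ and $\nu_i=\Hom(\cL_i,\cL_{i+1})$. For a virtual bundle $\xi$ made from the $\cL_i$ and $W$, put $\tw{\xi}=\Sigma^\xi I$.

Let $B_i$ be the constant object on the closed substack where $F_k=F_k'$ for all $k\neq i$. The diagonal is a divisor in this substack, with normal bundle $\nu_i$. If $j$ is its complement, put $T_i=j_!\one$ and $T_i^-=j_*\one$. Then
\begin{equation}\label{cross}
T_i=\cone(B_i\to I)[-1],\qquad \tw{\nu_i}*T_i^-=\cone(I\to\tw{\nu_i}*B_i).
\end{equation}
These are lifts of Rouquier's complexes \cite{Rou}.\\

\textbf{The trace:} Let $Y_r$ parametrize tuples $(V,g,v,F)$, where $\dim V=r$, $g\in GL(V)$, $F$ is a complete flag, and $v:W\to V$ is \emph{cyclic}, meaning $\sum_kg^kv(W)=V$. Equivalently,
$$(z-g,-v):V\oplus W\longrightarrow V$$
is onto for every $z\in\C$. Letting $z$ act by $g$ makes $V$ a quotient of the $\C[z]$-module $W[z]$. So $Y_r$ is a flag bundle over the Quot scheme of length $r$ quotients of $W\otimes\cO_{\Gm}$, and it is a smooth variety. Let $\gamma:Y_r\to\cH_r$ send a point to $(V,F,gF)$, and define
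$$\Phi_r(K)=p_!\big(\gamma^*K\otimes\Psi(\tr g)\big)\in\SH(BGL_n).$$

\begin{lemma}\label{trace}
$\Phi_r(K*K')\cong\Phi_r(K'*K)$.
\end{lemma}

\emph{Proof:} The left side is the pushforward of $K(F,F')\otimes K'(F',gF)\otimes\Psi(\tr g)$ from the variety of tuples $(V,g,v,F,F')$. Apply the automorphism $(F,F')\mapsto(F',gF)$, and note that $g$ identifies the points $(V,F,F')$ and $(V,gF,gF')$ of $\cH_r$. $\square$\\

\textbf{Closing off a strand:} For a kernel $K$ on $r-1$ strands, let $K^+$ be the kernel on $r$ strands obtained by pulling $K$ back to $\{F_1=F_1'\}$ along $V\mapsto V/F_1$ and extending by zero. By base change this operation is monoidal, and it raises the indices of $B_i,T_i,T_i^-,\cL_i$ by one. Throughout this discussion $\cG$ denotes $K\otimes\Psi(\text{trace})$ on whichever space is at hand.

Let $\Delta\subset Y_r$ be the locus $gF_1=F_1$. Dividing by $F_1$ and recording the eigenvalue $d$ of $g$ on $F_1$ gives a map
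$$\pi:\Delta\longrightarrow\Gm\times Y_{r-1}.$$
The fiber over $(d,V',g',v',\bar F)$ consists of the colength one submodules of $\ker(W[z]\to V')$ with quotient supported at $z=d$. Hence $\pi$ is the bundle of line quotients of
$$\Lambda=\ker\big((d-g',-v'):V'\oplus W\to V'\big),$$
and $F_1$ is the tautological quotient. The bundle $\Lambda$ has the same class as $W$ in $K$-theory.

We have $p_!(\cG|_\Delta)=\Phi_r(K^+)$. On $\Gm\times Y_{r-1}$ the trace is $d+\tr g'$, so there $p_!\cG=\Phi_{r-1}(K)[-1]$ by Lemma \ref{psi}. Pullback along $\pi$ therefore gives a map
$$\iota:\Phi_{r-1}(K)[-1]\longrightarrow\Phi_r(K^+).$$

For $r\geq2$ let $Z\subset Y_r$ be the locus $F_1\subset gF_2$. On $Z$ put
$$\ell=F_1,\quad V'=V/\ell,\quad \bar F_i=F_{i+1}/\ell,\quad \bar F_i'=gF_{i+1}/\ell,\quad b=\bar F_1'.$$
The variety $Z$ is smooth over the support of $B_1$, and $\Delta$ is the zero divisor of the map $\theta:\ell\to b$ induced by $g$. By base change,
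$$\Phi_r(K^+*B_1)=p_!(\cG|_Z),\qquad\Phi_r(K^+*T_1)=p_!(\cG|_{Z\setminus\Delta}).$$
The next proposition is the main computation of the paper.

\begin{proposition}\label{close}
For $r\geq2$ and every $K$, the composition of $\iota$ with the connecting map,
$$\Phi_{r-1}(K)[-1]\longrightarrow\Phi_r(K^+)\longrightarrow\Phi_r(K^+*T_1)[1],$$
is an equivalence.
\end{proposition}

\emph{Proof:} We contract $\Delta$ along $\pi$ to obtain a variety $\Omega$, and show that $p_!(\cG|_\Omega)=0$.

\emph{Step 1. Pencils.} Let $\cP$ be the smooth stack of tuples $(V',\bar F,\bar F',h,u)$ of the following kind. The space $V'$ has dimension $r-1$ and carries complete flags $\bar F,\bar F'$; put $b=\bar F_1'$. The map $h:V'\to V'/b$ has kernel $\bar F_1$ and sends $\bar F_i$ onto $\bar F_i'/b$. The map $u:W\to V'/b$ is such that
$$\delta(z):V'\oplus W\to V'/b,\qquad(x,w)\mapsto z\bar x-h(x)-u(w)$$
is onto for all $z$. The kernel $K$ pulls back to $\cP$. On $\mathbb P^1$ we have an exact sequence
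\begin{equation}\label{E}
0\to E\to(V'\oplus W)\otimes\cO\xrightarrow{\ \delta\ }(V'/b)\otimes\cO(1)\to0,\qquad E_\infty=b\oplus W.
\end{equation}

Consider a map $s:E\to b\otimes\cO(k)$ whose value at $\infty$ is the projection to $b$. Over $\A^1$ it extends to a polynomial map $\tilde s:V'\oplus W\to b$, unique up to adding multiples of the rows of $\delta$. Thus
$$\chi_s(z)=\det\big((\tilde s,\delta):V'\to b\oplus V'/b\big)$$
is well defined. The condition at $\infty$ makes it monic of degree $r-2+k$.

Let $N_k\to\cP$ parametrize such maps $s$ with $\chi_s(0)\neq0$, and let $N_k^0$ be the open part where $s$ vanishes nowhere. We call the sum of the roots of $\chi_s$ the trace of $s$. This defines $\cG$ on $N_k$.

The choices of a retraction $\lambda:V'\to b$ form an affine bundle over $\cP$. We may pull back to it in order to check that a map is an isomorphism or that an object vanishes. By the dual of (\ref{E}), for $k\geq0$ the maps $E\to b\otimes\cO(k)$ are the polynomial rows of degree $\leq k$ modulo multiples of $\delta$. So, given $\lambda$, points of $N_1$ and $N_2$ have the unique normal forms
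\begin{align}
s(x,w)&=z\lambda(x)+\lambda_1(x)+w_0(w),\label{nf1}\\
s(x,w)&=(z^2+cz)\lambda(x)+\lambda_1(x)+zw_1(w)+w_0(w),\label{nf2}
\end{align}
with $c\in\C$, $\lambda_1\in\Hom(V',b)$ and $w_0,w_1\in\Hom(W,b)$.

A point $(V',g',v',\bar F)$ of $Y_{r-1}$ gives a point of $\cP$, with $\bar F'=g'\bar F$ and $(h,u)=(g',v')$ mod $b$. It also gives the map $s=(z-g',-v')|_E$, for which $\chi_s=\det(z-g')$. By (\ref{nf1}), maps $s$ correspond bijectively to lifts $(g',v')$ of $(h,u)$. The lift is cyclic exactly when $s$ has no zero. Hence $Y_{r-1}\cong N_1^0$, compatibly with traces.

\emph{Step 2. Vanishing.} Let $q$ denote projections to $\cP$. In (\ref{nf2}) the condition $\chi_s(0)\neq0$ does not involve $c$, and the trace is $-c$ plus a function of the other variables. So $q_!(\cG|_{N_2})=0$ by Lemma \ref{psi}.

The zero scheme of $s$ lies in $\{\chi_s=0\}$, so it is finite over $N_2$. Take its flattening stratification. On the stratum where it has length $k$ it is cut out by a monic polynomial, and $s$ is uniquely this polynomial times a nowhere vanishing map. This stratum is therefore
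$$Pol_k\times N^0_{2-k},$$
where $Pol_k$ is the space of monic polynomials of degree $k$ with nonzero constant term. The trace is the sum of the traces of the two factors.

For $k\geq2$, the sum of the roots is a free coordinate $\A^1$ on $Pol_k$, so $q_!\cG$ vanishes on the stratum by Lemma \ref{psi}. Let $\Omega\subset N_2$ be the open union of the strata $k=0,1$. By localization, $q_!(\cG|_\Omega)=0$. Note that $\Omega$ is smooth over $\cP$, and that its two strata are $N_2^0$ and $\Gm\times Y_{r-1}$.

\emph{Step 3. The map $\varphi:Z\to\Omega$.} At a point of $Z$, the map $\Pi=(z-g,-v)$ taken modulo $gF_2$ kills $\ell$ and induces a pencil $\delta$. This gives a point of $\cP$. If $(x,w)\in E$ and $\tilde x\in V$ lifts $x$, then $\Pi(\tilde x,w)\in gF_2$. For $0\neq e_0\in\ell$, define $s$ by
$$\Pi(e_0,0)\wedge\Pi(\tilde x,w)=e_0\otimes s(x,w)\quad\text{in}\quad\textstyle\bigwedge^2gF_2=\ell\otimes b.$$
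This is independent of $e_0$ and $\tilde x$. Expanding the determinant along the column of $e_0$ gives $\chi_s=\det(z-g)$. So we obtain $\varphi:Z\to N_2$, preserving traces. On $\Delta$ we have $\Pi(e_0,0)=(z-d)e_0$, so $\varphi|_\Delta=\pi$.

We claim that $\varphi$ maps $Z\setminus\Delta$ isomorphically onto $N_2^0$. Choose $\lambda$ and identify $\ell$ with $b$ by $\theta$. The hyperplane $\{x\in V:\lambda(gx\bmod\ell)=0\}$ is complementary to $\ell$, so $V=\ell\oplus V'$ canonically. In this decomposition
$$g=\begin{pmatrix}d&\lambda'\\ \theta&g'\end{pmatrix},\qquad v=\begin{pmatrix}v_0\\ v'\end{pmatrix},$$
where $g'$ is the unique lift of $h$ with $\lambda g'=0$, and $v'$ is a lift of $u$. The free parameters are $d,\lambda',v_0$ and $\lambda v'$, and
$$s(x,w)=(z-d)\big(z\lambda(x)-\lambda v'(w)\big)-\lambda'(x)-v_0(w).$$
Comparison with (\ref{nf2}) shows that these parameters correspond bijectively to $(c,\lambda_1,w_1,w_0)$. The operator $g$ is invertible if and only if $\chi_s(0)\neq0$. Since $\Pi(e_0,0)$ never vanishes, $\Pi$ is onto at $z$ if and only if $s(z)\neq0$. This proves the claim. In particular, $\varphi$ maps $Z$ onto $\Omega$.

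\emph{Step 4. $\Omega$ is a variety and $\varphi$ is proper.} In the formal neighborhood of $z=\infty$, the kernel of $s\in N_2$ projects isomorphically to $W$. It is thus the graph of a series $\sum_{k\geq0}\mu_kz^{-k-1}$, where $\mu_k:W\to V'$ are regular on $N_2$.

The kernel of $\Pi$ is the graph of $(z-g)^{-1}v$, so on the image of $Z$ we have $\mu_k=g^kv\bmod\ell$. Hence $(\mu_0,\dots,\mu_{r-1}):W^{\oplus r}\to V'$ is onto at every point of $\Omega$. This identifies $V'$ with the tautological quotient on a Grassmannian, over which $\Omega$ is quasi-projective.

The characteristic polynomial map $Z\to Pol_r$ is proper, since the support map of the Quot scheme is proper. It factors through the separated scheme $\Omega$, so $\varphi$ is proper.

\emph{Step 5. Conclusion.} Let $J\in\SH(BGL_n)$, and let $T_{\cP}$ be the virtual tangent bundle of $\cP$ over $BGL_n$. On $\Omega$ we have $p^!J=\Sigma^{T_\Omega}p^*J=q^!(\Sigma^{T_{\cP}}J|_{\cP})$. By Step 2,
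$$\Hom\big(p_!(\cG|_\Omega),J\big)=\Hom\big(q_!(\cG|_\Omega),\Sigma^{T_{\cP}}J|_{\cP}\big)=0.$$
So $p_!(\cG|_\Omega)=0$, and the connecting map for the two strata of $\Omega$ is an equivalence. The unit $\cG\to\varphi_*\varphi^*\cG$ maps the localization triangle of $\Omega$ to that of $Z$. It is the identity on the open parts and $\iota$ on the closed parts. The proposition follows. $\square$\\

\textbf{Direct sum decompositions:} A word $w$ in the letters $1,\dots,r-1$ gives a product $B_w$ of the $B_i$. It also gives a closed planar graph $\Gamma_w$ on $r$ strands, with one thick edge for each letter.

\begin{corollary}\label{dsd}
There are isomorphisms, natural in $K$,
\begin{align*}
\sM\Phi_r(K^+)[1]&\cong\bigoplus_{k=0}^{n-1}\sM\Phi_{r-1}(K)(-k)[-2k],\\
\sM\Phi_r(K^+*B_1)[1]&\cong\bigoplus_{k=1}^{n-1}\sM\Phi_{r-1}(K)(-k)[-2k].
\end{align*}
\end{corollary}

\emph{Proof:} The first is the projective bundle formula for $\pi$, and $\iota$ is the inclusion of the summand $k=0$. By Proposition \ref{close}, the fiber $\sM\Phi_r(K^+*B_1)$ of the connecting map is isomorphic to the cone of $\iota$. $\square$\\

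In $\DM(\cH_r)$ we have the following relations, where twists $(k)[2k]$ are suppressed and $|i-j|>1$:
\begin{equation}\label{rel}
B_iB_j\cong B_jB_i,\quad B_iB_i\cong B_i\oplus B_i,\quad B_iB_{i+1}B_i\oplus B_{i+1}\cong B_{i+1}B_iB_{i+1}\oplus B_i.
\end{equation}
The second is the formula for a $\mathbb P^1$-bundle. For the third, let $B_{i,i+1}$ be the constant object on the stack of pairs of flags that agree outside steps $i$ and $i+1$. The space of chains defining $B_iB_{i+1}B_i$ is the blow-up of this stack along the support of $B_i$, which has codimension two. So $B_iB_{i+1}B_i\cong B_{i,i+1}\oplus B_i$, and likewise with $i$ and $i+1$ exchanged.

The next lemma is the usual induction for braid-like graphs, compare \cite{Ra}.

\begin{lemma}\label{red}
For every word $w$, the relations (\ref{rel}) give an isomorphism $B_w\oplus X\cong X'$, where $X$ and $X'$ are sums of words containing the letter $1$ at most once.
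\end{lemma}

\emph{Proof:} Use induction on $r$, and then on the number of letters $1$. Between two consecutive letters $1$ stands a word in $2,\dots,r-1$. By induction we may assume that it contains $2$ at most once. After commuting distant letters we find $B_1B_1$ or $B_1B_2B_1$, and (\ref{rel}) expresses these through words with fewer letters $1$. $\square$\\

A word with at most one letter $1$ is a cyclic rotation of $B_{w'}^+$ or of $B_{w'}^+B_1$, for a word $w'$ on $r-1$ strands. Call a motive over $BGL_n$ \emph{pure} if it is a finite sum of objects $\Z(k)[2k]$. Morphisms between pure motives are homogeneous matrices over $S=CH^*(BGL_n)$. Graded projective $S$-modules are free, so summands of pure motives are pure.

\begin{proposition}\label{pure}
The motive $\sM\Phi_r(B_w)[r]$ is pure, of rank $P_n(\Gamma_w)|_{q=1}$.
\end{proposition}

\emph{Proof:} We have $\sM\Phi_0(I)=\Z$. Purity follows by induction on $r$ from Lemma \ref{red}, Lemma \ref{trace} and Corollary \ref{dsd}. The rank is additive under (\ref{rel}) and invariant under rotation. It is multiplied by $n$ and by $n-1$ under the two operations of Corollary \ref{dsd}. By Lemma \ref{red} these rules determine it, and they are the graph skein relations of \cite{MOY} at $q=1$. $\square$\\

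\textbf{Planar graphs and matrix factorizations:} We must now identify the maps between these motives. Let $\cD_r$ be the diagrammatic Soergel category over $\Z$ \cite{EK,EW}, with $R=\Z[x_1,\dots,x_r]$. Its objects are sums of shifted words, which we again write $B_w$, and $\Hom$ includes morphisms of all degrees. We recall the facts that we need.
\begin{itemize}
\item The relations (\ref{rel}) hold up to shifts, and $\mathrm{End}(I)=R$.
\item There are degree one maps $I\to B_i$ and $B_i\to I$, the \emph{dots}, with composition $\pm(x_i-x_{i+1})$.
\item $B_i$ is self-dual, and $\mathrm{End}(B_i)$ is spanned by products of a polynomial on the left and a polynomial on the right.
\item A loop of color $i$ with $f'$ inside and $f$ outside equals $f\cdot(f'-s_if')$, where $s_i$ exchanges $x_i$ and $x_{i+1}$.
\end{itemize}

A \emph{state functor} is a family of additive, degree-preserving functors $\Theta$ from the $\cD_r$ to finitely generated free graded $S$-modules, such that
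$$\Theta(I)\cong A^{\otimes r}\{r(1-n)\}\ \text{ over }R\otimes S,\qquad \rank\Theta(B_w)=P_n(\Gamma_w)|_{q=1}.$$
The same definition applies over $S'=\Q[a_0,\dots,a_{n-2}]$. The next proof is an instance of the universal construction used for foams.

\begin{proposition}\label{unique}
Any two state functors over $S$, or over $S'$, are isomorphic.
\end{proposition}

\emph{Proof:} We treat $S$; for $S'$ only the field $\Q$ is needed below. Let $\varepsilon:A^{\otimes r}\to S$ take the coefficient of $(x_1\cdots x_r)^{n-1}$. For $B\in\cD_r$ consider the maps
\begin{equation}\label{fac}
\Hom(I,B)\otimes S\longrightarrow\Theta(B)\longrightarrow\Hom_\Z\big(\Hom(B,I),S\big),
\end{equation}
given by $\phi\mapsto\Theta(\phi)1$ and $y\mapsto(\psi\mapsto\varepsilon(\Theta(\psi)y))$. Their composition is the pairing $\varepsilon(\psi\phi)$, which does not depend on $\Theta$. It suffices to show that the first map is onto and the second is injective.

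Fix a field $\Bbbk$, and let $\rho(B)$ be the rank of the pairing over $\Bbbk$ after setting all $a_i=0$. Then $\rho$ is additive and $\rho(B)\leq\rank\Theta(B)$. We show that equality holds.

First, $\rho(B_iB)=\rho(BB_i)$. By self-duality both pairings are defined on $\Hom(B_i,B)\times\Hom(B,B_i)$. They are obtained by closing $\psi\phi\in\mathrm{End}(B_i)$ to the left or to the right and applying $\varepsilon$. On the spanning elements they give $\varepsilon(f(f'-s_if'))$ and $\varepsilon(f'(f-s_if))$. These agree because $\varepsilon$ is symmetric.

Next let $B\in\cD_{r-1}$, and choose morphisms $\phi,\psi$ giving a nonsingular minor of size $\rho(B)$. Multiplying them by $x_1^k$ and $x_1^l$, for $0\leq k,l\leq n-1$, shows that $\rho(B^+)\geq n\rho(B)$. For $B^+B_1$, take $0\leq k,l\leq n-2$ and add a dot. Up to a common sign the pairing becomes
$$\varepsilon\big(x_1^{k+l}(x_1-x_2)\psi\phi\big)=\delta_{k+l,n-2}\,\varepsilon(\psi\phi)-\delta_{k+l,n-1}\,\varepsilon(x_2\psi\phi).$$
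This matrix is block anti-triangular with invertible blocks on the anti-diagonal. So $\rho(B^+B_1)\geq(n-1)\rho(B)$.

By induction on $r$, the nonnegative additive function $\rank\Theta-\rho$ vanishes on words with at most one letter $1$. By Lemma \ref{red} it vanishes on all words.

So, modulo the $a_i$ and over every field, the first map in (\ref{fac}) is onto and the second is injective. The first is then onto by the graded Nakayama lemma. The second is injective because it has a nonzero maximal minor. $\square$\\

We apply this to three state functors.

\emph{Cohomology.} By the theorem of Riche and Williamson \cite[\S10]{RiW}, $\cD_r$ is monoidally equivalent to the category of shifted Bott-Samelson complexes of sheaves of abelian groups on the stack of pairs of flags. (Its hypothesis, Demazure surjectivity, holds over $\Z$ for $GL_r$.) Up to signs, the dots go to the maps in (\ref{cross}), and $x_i$ acts by $c_1(\cL_i)$. Put
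$$\Theta(B_w)=H^*_{U(n)}\big(\Phi_r(B_w)[r],\Z\big)\{r(n-1)+|w|\},$$
where $|w|$ is the length of $w$. Here $\Phi_r$ is applied to sheaves, and we make $\Theta$ covariant by the reflection of $\cD_r$, which exchanges the two dots.

By Proposition \ref{pure} this module is free of the right rank, and it coincides with $\bigoplus_k\Hom(\sM\Phi_r(B_w)[r],\Z(k)[2k])$. Apply the projective bundle formula $r$ times. The bundles $\Lambda$ have the Chern classes of $W$, so $\Theta(I)\cong A^{\otimes r}\{r(1-n)\}$, where $x^n+\dots+a_0=c_n(\Hom(W,\cL_i))$.

\emph{Matrix factorizations.} Work over $S'$, and let $\mathbf B_w$ be the Bott-Samelson bimodule of $w$. Symmetric polynomials act equally on its two sides. So its tensor product with the factorizations of \cite{Kr} for the $r$ closing arcs is a $2$-periodic complex. The cohomology of this complex is a functor $\Theta$ on $\cD_r$, with the required value on $I$.

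We check that $\Theta(B_w)$ is Krasner's $H(\Gamma_w)$; compare \cite{Be,Ra}. Before closing up, the graph has a Koszul factorization $\{\mathbf b,\mathbf c\}$, where $\mathbf c$ is a regular sequence with quotient $\mathbf B_w\otimes S'$. Projection to Koszul degree zero, modulo $\mathbf c$, maps $C(\Gamma_w)$ onto our complex. The kernel has a finite grading by Koszul degree. Its differential has components of degrees $-1,0,1$, and the first of these is exact. Hence the kernel is acyclic: the lowest term of any cycle can be removed by subtracting a boundary.

In Koszul degree zero and modulo $\mathbf c$, the matrices of $\chi_0$ and $\chi_1$ in \cite{Kr} have rows $(x_4-x_2,\,0)$ and $(1,\,0)$. So $\chi_0$ and $\chi_1$ induce the two dots, up to sign. Finally, modulo the $a_i$ the cohomology of $C(\Gamma_w)$ lies in one parity and has graded dimension $P_n(\Gamma_w)$ \cite{KR}. So $H(\Gamma_w)$ is free of that rank.

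\emph{Foams.} The generators of $\cD_r$ can be drawn as foams, the dots being the zip and the unzip, and the relations of $\cD_r$ then hold \cite{MV,QR}; see \cite{ETW} for the compatibility with the evaluation of \cite{RoW}. The state spaces of \cite{RoW} are free over $S$, of graded rank $P_n(\Gamma_w)$, with $A$ for each circle. They therefore form a state functor.

By Proposition \ref{unique}, the first and third functors are isomorphic, and they give the second after tensoring with $S'$.

\section{Braids and spectra}

As in \cite{KR,Kr}, the two crossings are assigned the complexes
\begin{equation}\label{KRcross}
\sigma_i:\ I\{1-n\}\to B_i\{-n\},\qquad \sigma_i^{-1}:\ B_i\{n\}\to I\{n-1\},
\end{equation}
in degrees $0,1$ and $-1,0$ respectively. We call $\sigma_i$ positive. For a braid word $\beta$ with closure $L$, the complex $C_n(L)$ is a state functor applied to the product of these complexes.

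Let $\beta$ have $r$ strands and writhe $e$. Let $T_\beta$ be the convolution of the kernels $T_i$ for the letters $\sigma_i$ and $\tw{\nu_i}*T_i^-$ for the letters $\sigma_i^{-1}$.

For a component $c$ of $L$, let $r_c$ be its number of strands and $e_c$ the signed number of its self-crossings. Its permutation is an $r_c$-cycle, so $k_c=(r_c-e_c+1)/2$ is an integer. Choose a position $i(c)$ at which $c$ meets the start of the braid, and put
$$\tau_i=\Hom(W,\cL_i)-\cO,\qquad\xi_\beta=\sum_ck_c\,\tau_{i(c)}.$$
We define
$$\fX_n(\beta)=\Phi_r\big(\tw{\xi_\beta}*T_\beta\big)[r+e].$$

\textbf{Example:} We have $Y_1=\Gm\times\mathbb P$, where $\mathbb P$ is the space of line quotients of $W$, and $\tau_1=T_{\mathbb P}$. By Lemma \ref{psi}, the trivial braid on one strand gives $p_!\Sigma^{T_{\mathbb P}}\one=\Sigma^\infty\mathbb P_+$.

\begin{theorem}\label{inv}
If $\beta$ and $\beta'$ have isotopic closures, then $\fX_n(\beta)\cong\fX_n(\beta')$, for any choices of the $i(c)$.
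\end{theorem}

This is proved in the next section.\\

\textbf{The spectrum as a Thom spectrum} \ Let $\beta=\sigma_{i_1}^{\pm1}\cdots\sigma_{i_l}^{\pm1}$. Let $M_\beta$ be the smooth variety of tuples $(V,g,v,F^0,\dots,F^l)$, where $v$ is cyclic, $F^l=gF^0$, and $F^{j-1},F^j$ agree outside step $i_j$. It carries the divisors
$$D_0=\{\tr g=1\},\qquad D_j=\{F^{j-1}=F^j\}\quad(1\leq j\leq l).$$
They have normal crossings. For $D_0$ this is because rescaling $g$ preserves the other divisors.

Let $M^\circ_\beta$ be the complement of the $D_j$ of the positive crossings. Let $\partial\subset M_\beta^\circ$ be the union of $D_0$ and the $D_j$ of the negative crossings. By (\ref{gysin}), $\fX_n(\beta)$ is the relative Thom spectrum
\begin{equation}\label{thom}
(M^\circ_\beta,\partial)^{\zeta}\,[r+e],\qquad\zeta=\xi_\beta+\sum_{j\ \mathrm{negative}}\nu_{i_j}(F^{j-1})-T_{M_\beta}.
\end{equation}
Here a pair stands for the total cofiber of the cube of intersections of the divisors.

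Taking complex points sends affine bundles to $U(n)$-homotopy equivalences, Nisnevich squares to homotopy pushouts, and representation spheres to representation spheres. So it defines a functor from $\SH(BGL_n)$ to genuine $U(n)$-spectra. We let $X_n(L)$ be the image of $\fX_n(L)$; it is given by the same formula (\ref{thom}). It is finite, because a smooth $GL_n$-variety has an equivariant compactification with normal crossing boundary, and hence the homotopy type of a finite $U(n)$-complex.\\

\textbf{Link Homology} \ We prove parts $1)$ and $2)$ of Theorem \ref{main}.

In $\DM(BGL_n)$ we have $\Hom(\Z(i)[2i],\Z(j)[2j+k])=0$ for $k>0$, since motivic cohomology of smooth varieties vanishes in these degrees. By \cite{Bo,So}, the thick subcategory generated by the pure motives therefore has an exact functor to the homotopy category of bounded complexes of pure motives. This functor sends the totalization of a cube of pure motives to the total complex of the cube. Composing it with $\bigoplus_j\Hom(-,\Z(j)[2j])$ gives a complex of free graded $S$-modules, well defined up to homotopy. This is what we call the \emph{weight complex}.

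By (\ref{cross}), $\sM\fX_n(\beta)$ is the totalization of the cube of resolutions of $\beta$. Suppose the vertex $w$ has $t_+$ thick edges at positive crossings and $t_-$ at negative ones. The motive at this vertex is
$$\sM\Phi_r(B_w)[r](k)[2k],\qquad k=t_-+(n-1)\sum_ck_c,$$
which is pure by Proposition \ref{pure}. So the weight complex is the cohomological state functor applied to the cube, with the dots as edge maps. The shift $[e]$ puts the terms in the homological degrees of (\ref{KRcross}).

It remains to compare quantum degrees. We have $2\sum_ck_c=r-e+2\,lk+m$. Hence a class of degree $j$ in $\Theta(B_w)$ has cohomological degree
$$j-r(n-1)-t_+-t_-+2k=\big(j-t_++t_--(n-1)e\big)+\eta.$$
The bracket is its quantum degree according to (\ref{KRcross}). Together with Proposition \ref{unique}, this proves $1)$.

The cube filters $X_n(L)$. The cohomology of its vertices is free over $S$. So for each of the three groups $G$ we obtain a spectral sequence
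$$E_1=C_n(L)\{\eta\}\otimes_SH^*(BG,\Z)\ \Longrightarrow\ H^*_G(X_n(L),\Z).$$
Replace $BG$ by smooth algebraic approximations and take rational coefficients. This is then a spectral sequence of mixed Hodge structures \cite{Hu}, in which $E_1^{i,j}$ is pure of weight $j$. The differential $d_k$ lowers $j$ by $k-1$, so it vanishes for $k\geq2$. Thus $E_2$ is the associated graded of the weight filtration.

The generators of $H^*(BG)$ act by maps of mixed Hodge structures, up to Tate twist. So Deligne's functorial splitting of the weight filtration over $\C$ is a splitting of modules. Having such a splitting is a linear condition, so one exists over $\Q$. Finally, $H^*(BSU(n),\Q)=S'$, where we have identified the complex with Krasner's. This proves $2)$. $\square$

\section{Invariance under the Markov moves}

\textbf{R2:} Consider $T_i*T_i^-$ over a pair $(F,F'')$. We push forward along the affine line of middle flags $F'\neq F$, which is a torsor under $\nu_i^\vee$.

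Where $F\neq F''$, this line has the section $F'=F''$, and the result is zero by Lemma \ref{psi}. Where $F=F''$, the object $T_i^-$ is constant on the line, and the result is $\Sigma^{-\nu_i^\vee}\one$. So $T_i*T_i^-\cong\tw{-\nu_i}$. In the same way $T_i^-*T_i\cong\tw{-\nu_i}$. Hence $T_i$ is invertible, with inverse $\tw{\nu_i}*T_i^-$. $\square$\\

\textbf{R3:} A chain of flags following a reduced word, with consecutive flags distinct, is determined by its two ends. So $T_i*T_{i+1}*T_i$ and $T_{i+1}*T_i*T_{i+1}$ are both the extension by zero of $\one$ from the same Bruhat stratum. The same argument gives $T_i*T_j\cong T_j*T_i$ for $|i-j|>1$. Thus $T_\beta$ depends only on the braid. $\square$\\

\textbf{Conjugation:} Where $F$ and $F'$ differ exactly in step $i$, there are canonical isomorphisms $\cL_k(F)\cong\cL_{s_i(k)}(F')$. So
$$\tw{\xi}*T_i\cong T_i*\tw{s_i\xi},$$
and the same holds for $T_i^{-1}$. In other words, the twists $\tau_i$ slide along the strands. By Lemma \ref{trace} they also slide around the closure, so the choice of $i(c)$ does not matter. The same lemma now gives invariance under conjugation. $\square$\\

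\textbf{Positive stabilization:} Let $\beta$ have $r-1$ strands. Add a strand on the left, and call the result $\beta^+$. For $\beta^+\sigma_1^{\pm1}$ we choose all $i(c)\geq2$.

Passing to $\beta^+\sigma_1$ leaves every $k_c$ unchanged and raises the sum of the number of strands and the writhe by $2$. Proposition \ref{close}, with $K=\tw{\xi_\beta}*T_\beta$, gives
$$\Phi_r(K^+*T_1)[2]\cong\Phi_{r-1}(K).$$
This is the required equivalence. $\square$\\

\textbf{Negative stabilization:} Passing to $\beta^+\sigma_1^{-1}$ leaves that sum unchanged, and raises $k_c$ by one on the stabilized component. Since twists slide, it suffices to prove that, for every $K$,
\begin{equation}\label{neg}
\Phi_r(K^+*T_1^{-1})\cong\Phi_{r-1}(K*\tw{-\tau_1}).
\end{equation}
Let $i:\Delta\to Z$ and $j:Z\setminus\Delta\to Z$ be the inclusions. The triangle $j_!\one\to j_*\one\to i_*i^*j_*\one$ gives
$$\Phi_r(K^+*T_1)\longrightarrow\Phi_r(K^+*T_1^-)\longrightarrow Q\longrightarrow\Phi_r(K^+*T_1)[1],$$
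where $Q=p_!(\cG|_\Delta\otimes i^*j_*\one)$.

The normal bundle of $\Delta$ is $N=\Hom(\ell,b)$. By (\ref{gysin}), $i^*j_*\one$ is the cone of the Euler class $\Sigma^{-N}\one\to\one$. This cone is also the $*$-pushforward of $\one$ from $N\setminus0$.

A point of $N\setminus0$ over $\Gm\times Y_{r-1}$ is a line quotient of $\Lambda$ together with an isomorphism of that line with $b$. So $N\setminus0=\Hom(\Lambda,b)\setminus0$, and therefore
$$\pi_*i^*j_*\one=\cone\big(\Sigma^{-\Hom(\Lambda,b)}\one\to\one\big).$$
We may replace $\Lambda$ by $W$ in the twist. Lemma \ref{psi} then gives a triangle
$$\Phi_{r-1}(K)[-1]\longrightarrow Q\longrightarrow\Phi_{r-1}\big(K*\tw{-\Hom(W,\cL_1)}\big).$$
Its first map is $\iota$ followed by the map induced by $\one\to i^*j_*\one$. So the composition $\Phi_{r-1}(K)[-1]\to Q\to\Phi_r(K^+*T_1)[1]$ is the equivalence of Proposition \ref{close}. The fiber of the second arrow is thus the cone of the first:
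$$\Phi_r(K^+*T_1^-)\cong\Phi_{r-1}\big(K*\tw{-\Hom(W,\cL_1)}\big).$$

Finally, $T_1^{-1}=\tw{\nu_1}*T_1^-$. On $Z$ this $\nu_1$ is $\Hom(\ell,b)$, which $\theta$ trivializes away from $\Delta$. Hence $\Sigma^{\nu_1}j_*\one\cong\Sigma^{\cO}j_*\one$, and (\ref{neg}) follows.

By Markov's theorem this completes the proof of Theorem \ref{inv}. $\square$

\section{Remarks}

Let $W=W_1\oplus\dots\oplus W_k$ with $\dim W_a=n_a$, and let $\mathbb T$ act by a separate scalar on each summand.

\begin{proposition}\label{fixed}
The geometric $\mathbb T$-fixed points of $X_n(L)$ are given by part $3)$ of Theorem \ref{main}, where $X_{n_a}(\emptyset)=S^0$.
\end{proposition}

\emph{Proof:} We must replace the pair in (\ref{thom}) by its fixed locus, and $\zeta$ by its invariant part.

At a fixed point, $(V,g,v)$ is a direct sum of quotients $(V_a,g_a,v_a)$ of the $W_a[z]$, and each flag is a shuffle of flags in the $V_a$. This colors the strands at every level of the braid. At a crossing of two strands of the same color, the next flag is any point of the projective line. At a crossing of different colors, it either equals the previous flag or exchanges the two colors. In the first case the whole fixed component lies in $D_j$, so it is removed or collapsed, and contributes nothing.

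Since $F^l=gF^0$, the remaining components are indexed by colorings of the components of $L$. Each is a product $\prod_aM^\circ_{\beta_a}$, where $\beta_a$ is the sub-braid of color $a$, taken with $W_a$.

The invariant part of $\zeta$ is the sum of the corresponding bundles for the $\beta_a$, because $\nu$ has no invariant part at a crossing of different colors. The number $r+e$ exceeds the sum of the corresponding numbers for the $\beta_a$ by $2\sum_{a<b}lk(L_a,L_b)$.

It remains to compare the divisor $\sum_a\tr g_a=1$ with the union of the divisors $\tr g_a=1$. Put $y_a=\mathrm{Re}\,\tr g_a$. Rescaling the $g_a$ preserves all the other divisors. So, up to homotopy, we may replace our divisors by the open sets $\{\sum y_a>0\}$ and $\{y_a>0\}$.

The inclusion $\{\sum y_a>0\}\subset\bigcup_a\{y_a>0\}$ is a homotopy equivalence. Indeed, consider pairs $(x,t)$ with $t\in\mathbb R_{>0}^k$ and $\sum t_ay_a(x)>0$. This space projects to the union with nonempty open convex fibers, and rescaling by $t$ identifies it with $\mathbb R_{>0}^k\times\{\sum y_a>0\}$. The same holds on every intersection of the other divisors. So the fixed pair is the product of the pairs for the $\beta_a$. $\square$\\

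For a forest $\mathsf G$, let $L_{\mathsf G}$ be the link with an unknot for each vertex and a positive Hopf clasp for each edge. It is obtained from an unlink by repeatedly adding meridians. The following proposition is part $4)$ of Theorem \ref{main}.

\begin{proposition}
Let $\mathsf G$ be the path and $\mathsf G'$ the star on four vertices. Then $C_n(L_{\mathsf G})\simeq C_n(L_{\mathsf G'})$ as complexes of graded $S$-modules. For $n\geq3$ the $U(n)$-spectra $X_n(L_{\mathsf G})$ and $X_n(L_{\mathsf G'})$ are not equivalent.
\end{proposition}

\emph{Proof:} After conjugating $\beta$, adding a meridian to any given component replaces $\beta$ by $\beta^+\sigma_1^2$. The complex of $\sigma_1^2$ has the standard reduction
$$I\{2-2n\}\longrightarrow B_1\{1-2n\}\longrightarrow B_1\{-1-2n\},$$
where the last map is the difference of the left and right actions of $x_1$.

This map vanishes on $\Theta(B^+B_1)$. Indeed, $x_1$ slides through $B^+$, the two actions agree on $\Hom(I,B^+B_1)$, and the first map of (\ref{fac}) is onto. The first two terms form a shift of the complex of $\beta^+\sigma_1$. By Corollary \ref{dsd}, adding a meridian therefore replaces $C_n(L)$ by
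$$C_n(L)\{1-n\}\ \oplus\ \bigoplus_{k=1}^{n-1}C_n(L)\{-1-n-2k\}[-2].$$
So $C_n(L_{\mathsf G})$ depends only on the numbers of vertices and edges, which proves the first claim.

Adding a meridian raises $\eta$ by $3(n-1)$. Let $u$ record degree $2$. By part $2)$ of Theorem \ref{main}, adding a meridian multiplies the Poincar\'e polynomial of $X_n$ by $1+u+\dots+u^{n-1}$. So for every forest this polynomial is $(1+u+\dots+u^{n-1})^m$, where $m$ is the number of vertices.

Apply Proposition \ref{fixed} with $(n_1,n_2)=(n-1,1)$, and put $y=1+u+\dots+u^{n-2}$. The fixed points have Poincar\'e polynomial $\sum_Ju^{cut(J)}y^{|J|}$. Here $J$ runs over sets of vertices, and $cut(J)$ counts the edges leaving $J$. For the path and the star we get, respectively,
\begin{align*}
&1+y^4+(2u+2u^2)(y+y^3)+(2u+2u^2+2u^3)y^2,\\
&1+y^4+(3u+u^3)(y+y^3)+6u^2y^2.
\end{align*}
The difference is $-uy(1-u)^2(1-y)^2$, which is nonzero for $n\geq3$. $\square$\\

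Every $U(n)$-equivariant cohomology theory, for instance equivariant $K$-theory, can now be evaluated on $X_n(L)$ to give a link invariant with value $\mathbb{CP}^{n-1}$ on the unknot.

Several questions remain. The integral complex is recovered from $\fX_n(L)$, but we have not proved that the spectral sequence converging to $H^*_{U(n)}(X_n(L),\Z)$ degenerates over $\Z$. We have not treated colored links or maps induced by cobordisms. Finally, $X_n(L)$ is not a wedge over quantum gradings, as the unknot already shows, so it is a refinement of a different kind from that of \cite{LS}. We do not know how the two are related when $n=2$.

\begin{thebibliography}{99}

\bibitem{AHM} A. Alishahi, K. Hendricks, C. Y. Mak, Symmetries of symplectic Khovanov-Rozansky homology, arXiv:2611.23437.

\bibitem{Ay} J. Ayoub, Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti, J. Inst. Math. Jussieu 9 (2010).

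\bibitem{Be} H. Becker, Khovanov-Rozansky homology via Cohen-Macaulay approximations and Soergel bimodules, arXiv:1105.0702.

\bibitem{Bo} M. Bondarko, Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes, J. K-Theory 6 (2010).

\bibitem{CD} D.-C. Cisinski, F. D\'eglise, Integral mixed motives in equal characteristic, Doc. Math., Extra Volume (2015).

\bibitem{ETW} M. Ehrig, D. Tubbenhauer, P. Wedrich, Functoriality of colored link homologies, arXiv:1703.06691.

\bibitem{EK} B. Elias, M. Khovanov, Diagrammatics for Soergel categories, Int. J. Math. Math. Sci. (2010).

\bibitem{EW} B. Elias, G. Williamson, Soergel calculus, Represent. Theory 20 (2016).

\bibitem{Ho} M. Hoyois, The six operations in equivariant motivic homotopy theory, Adv. Math. 305 (2017).

\bibitem{Hu} A. Huber, Realization of Voevodsky's motives, J. Algebraic Geom. 9 (2000); corrigendum, 13 (2004).

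\bibitem{JLS} D. Jones, A. Lobb, D. Sch\"utz, An $sl_n$ stable homotopy type for matched diagrams, Adv. Math. 356 (2019).

\bibitem{KhRa} A. Khan, C. Ravi, Generalized cohomology theories for algebraic stacks, arXiv:2106.15001.

\bibitem{KR} M. Khovanov, L. Rozansky, Matrix factorizations and link homology, Fund. Math. 199 (2008).

\bibitem{Ki} N. Kitchloo, Symmetry breaking and link homologies I, arXiv:1910.07443.

\bibitem{Kr} D. Krasner, Equivariant $sl(n)$-link homology, arXiv:0804.3751.

\bibitem{LS} R. Lipshitz, S. Sarkar, A Khovanov stable homotopy type, J. Amer. Math. Soc. 27 (2014).

\bibitem{MV} M. Mackaay, P. Vaz, The diagrammatic Soergel category and $sl(N)$-foams, for $N>3$, arXiv:0911.2485.

\bibitem{Ma} C. Manolescu, Link homology theories from symplectic geometry, Adv. Math. 211 (2007).

\bibitem{Me} T. Mej\'ia G\'omez, Khovanov-Rozansky homologies, Bott-Samelson spaces and twisted cohomology, arXiv:2409.02940.

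\bibitem{MOY} H. Murakami, T. Ohtsuki, S. Yamada, Homfly polynomial via an invariant of colored plane graphs, Enseign. Math. 44 (1998).

\bibitem{QR} H. Queffelec, D. Rose, The $sl_n$ foam 2-category: a combinatorial formulation of Khovanov-Rozansky homology via categorical skew Howe duality, Adv. Math. 302 (2016).

\bibitem{Ra} J. Rasmussen, Some differentials on Khovanov-Rozansky homology, Geom. Topol. 19 (2015).

\bibitem{RiW} S. Riche, G. Williamson, Tilting modules and the $p$-canonical basis, Ast\'erisque 397 (2018).

\bibitem{RoW} L.-H. Robert, E. Wagner, A closed formula for the evaluation of foams, Quantum Topol. 11 (2020).

\bibitem{RsW} D. Rose, P. Wedrich, Deformations of colored $sl_N$ link homologies via foams, Geom. Topol. 20 (2016).

\bibitem{Rou} R. Rouquier, Categorification of the braid groups, arXiv:math/0409593.

\bibitem{So} V. Sosnilo, Theorem of the heart in negative K-theory for weight structures, Doc. Math. 24 (2019).

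\bibitem{Tr} M.-T. Trinh, From the Hecke category to the unipotent locus, arXiv:2106.07444.

\bibitem{Wa} J. Wang, Colored $sl(N)$ homology and $SU(N)$ representations, arXiv:2211.08409.

\bibitem{WW} B. Webster, G. Williamson, A geometric construction of colored HOMFLYPT homology, arXiv:0905.0486.

\bibitem{Wu} H. Wu, Equivariant colored $sl(N)$-homology for links, J. Knot Theory Ramifications 21 (2012).

\end{thebibliography}

\end{document}
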